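\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\floor}[1]{\left\lfloor #1\right\rfloor}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Simplicial volume and flat sectors in nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if a closed nonpositively curved $n$-manifold has zero simplicial volume, then every point of negative Ricci curvature is the apex of a flat sector carrying a large space of parallel Jacobi fields. We deduce that the simplicial volume is positive whenever the $(\floor{n/2}+2)$-Ricci curvature is negative and $n\neq6$. In dimensions three and four this hypothesis is that of a conjecture of Gromov.
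\end{abstract}

\maketitle

\section{Introduction and Results}

Let $M$ be a closed connected oriented $n$-manifold. Its \emph{simplicial volume} is
\[
\norm{M}=\inf\Big\{\sum_i|a_i|\ :\ \sum_ia_i\sigma_i\text{ is a real singular cycle representing }[M]\Big\}.
\]
For a nonorientable manifold one takes half the value on the orientation cover. Thurston and Gromov \cite{Thurston,Gromov} proved that $\norm M>0$ in negative curvature. Tori and graph manifolds show that nonpositive curvature is not enough, and the following is expected to be the right additional assumption.

\begin{conj}[Gromov, see \cite{Savage,CW}]\label{conj}
If $M$ has nonpositive sectional curvature and negative Ricci curvature, then $\norm M>0$.
\end{conj}

The conjecture holds for locally symmetric spaces by Lafont--Schmidt \cite{LS} and Bucher \cite{Bucher}. Connell and Wang \cite{CW} proved it in dimension three, and asked whether negative Ricci curvature at one point suffices. Kim and Wan \cite{KW} proved it in dimension four, building on Connell--Ruan--Wang \cite{CRW}; see \cite{KLW} for the vanishing counterpart. The four-dimensional proof passes through the Euler characteristic.

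In general dimension the results of Connell and Wang use a stronger curvature condition, which we recall. Throughout, $M$ is closed, smooth and nonpositively curved, $X$ is its universal cover and $\Gamma=\pi_1(M)$.

\begin{defn}
For $v,w\in T_xM$ put $k(v,w)=-\ip{R(v,w)w,v}\geq0$. For a subspace $V\subset T_xM$ put
\[
Z(V)=\{w\in T_xM:\ k(v,w)=0\text{ for all }v\in V\},
\]
and write $Z(v)=Z(\R v)$. We say that $\Ric_j<0$ at $x$ if $\dim Z(v)<j$ for every nonzero $v\in T_xM$.
\end{defn}

This is negativity of the $j$-Ricci curvature of \cite{CW17,CW}. The case $j=2$ is negative sectional curvature and the case $j=n$ is negative Ricci curvature. By \cite{CW17,CW}, $\norm M>0$ if $\Ric_{\floor{n/4}+1}<0$ at some point. We prove:

\begin{thm}\label{thm:ricci}
Let $n\geq3$, $n\neq6$. If $\Ric_{\floor{n/2}+2}<0$ everywhere, then $\norm M>0$.
\end{thm}

For $n=3,4$ this is Conjecture \ref{conj}, and for $n=4$ we simply quote \cite{KW}. For $n=5$ it proves the conjecture unless some Jacobi operator $R(\cdot,v)v$ has rank one. We do not prove the full conjecture in any dimension $n\geq5$.

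The hypothesis of Theorem \ref{thm:ricci} allows curvature to vanish on subspaces of more than half the dimension. The following notion isolates the resulting difficulty.

\begin{defn}
A subspace $V\subset T_xM$ is \emph{flat} if $V\subset Z(V)$. A flat subspace is \emph{excessive} if $\dim V+\dim Z(V)>n$.
\end{defn}

\begin{example}
Let $q=\floor{n/2}+1$ and give $\R^q\times\mathbb H^{n-q}$ the warped product metric $|dz|^2+(1+|z|^2)^2g_{\mathbb H}$, where $\mathbb H^1=\R$. This is a Hadamard manifold with $\Ric_{q+1}<0$. It is foliated by flats of dimension $q$, whose tangent spaces are excessive. Thus the hypothesis of Theorem \ref{thm:ricci} is compatible with having an excessive subspace at every point of an open set.
\end{example}

A \emph{flat sector} is a convex subset of $X$ isometric to an infinite planar sector of angle in $(0,\pi)$. A vector field $a$ along a flat sector or a flat plane is \emph{null} if $k(w,a)=0$ for every vector $w$ tangent to it. A parallel null field restricts to a parallel Jacobi field on every segment. Our main result says that when the simplicial volume vanishes, excessive subspaces exist and propagate to infinity in two independent directions.

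\begin{thm}\label{thm:main}
Suppose $\norm M=0$, and let $p\in X$ be a point of negative Ricci curvature. Then there are an excessive subspace $V\subset T_pX$ and a flat sector with apex $p$ such that every vector of $V$ extends to a parallel null field along the sector.
\end{thm}

\begin{cor}\label{cor:point}
If $\Ric_{\floor{n/2}+1}<0$ at some point, then $\norm M>0$.
\end{cor}

Indeed, there is no excessive subspace at such a point. To go further one has to use both halves of Theorem \ref{thm:main} together. This also gives a trade-off between rank and curvature. Recall that the \emph{rank} of a complete geodesic is the dimension of its space of parallel Jacobi fields.

\begin{thm}\label{thm:rank}
Let $2\leq r\leq n$. If every geodesic of $M$ has rank at most $r$, and $\Ric_{n+2-r}<0$ at some point, then $\norm M>0$.
\end{thm}

\begin{remark}
The proof of Theorem \ref{thm:main} does not straighten simplices. A theorem of Gaifullin \cite{Gaifullin} replaces efficient cycles by maps of large degree from manifolds of bounded geometry. In the homotopy class of such a map we minimize the trace norm of the differential plus a convex potential. The potential is of the kind used in the barycenter method \cite{BCG,LS,CW}. We then estimate the minimizer with a Dirac operator.

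Deformed Dirac operators and their localization go back to Callias \cite{Callias} and Witten \cite{Witten}, and their use to constrain singular values of maps to Gromov--Lawson \cite{GL} and Llarull \cite{Llarull}. Excessive subspaces are instances of the rank-decreasing subspaces of Gurvits \cite{Gurvits}. Lemma \ref{lem:limit} is an infinitesimal form of a convexity argument of Bangert and Schroeder \cite{BS}.
\end{remark}

\section{Flat Sectors and Minimizing Maps}

\subsection{Flat subspaces and Busemann functions}

The function $k$ is a nonnegative quadratic form in each variable. Hence $Z(V)$ is a linear subspace, and $k(v,w)=0$ implies
\begin{equation}\label{eq:zero}
R(v,w)w=R(v,w)v=0,\qquad \ip{(\nabla R)(v,w)w,v}=0,
\end{equation}
the last identity because $k$ has a minimum there. If $V$ is flat, then $(a,b,c)\mapsto R(a,b)c$ is alternating on $V$, so it vanishes on $V$ by the first Bianchi identity.

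We write $B_\xi$ for a Busemann function of $\xi\in\partial X$. It is $C^2$ with bounded Hessian. A vector $a\in T_xX$ lies in the kernel of $\nabla^2B_\xi$ exactly when it extends to a parallel Jacobi field along the ray from $x$ to $\xi$ \cite{HI}.

\begin{lem}\label{lem:dist}
For $C\subset X$ a point or a complete geodesic, let $f_C=\sqrt{1+d(\cdot,C)^2}$. This function is smooth, convex and $1$-Lipschitz.
\begin{enumerate}
\item At each point the kernel of $\nabla^2f_C$ has dimension at most one.
\item Suppose $x_m\to p$, that subspaces $V_m\subset T_{x_m}X$ converge to $V$ with $\dim V\geq2$, and that $\nabla^2f_{C_m}|_{V_m}\to0$. Then a subsequence of $f_{C_m}-f_{C_m}(p)$ converges in $C^1_{loc}$ to a Busemann function $B_\xi$, and $V\subset\ker\nabla^2B_\xi$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $d=d(\cdot,C)$ and $f=f_C$. Since $\nabla^2(d^2/2)\geq\nabla d\otimes\nabla d$, we have $\nabla^2f\geq f^{-3}\nabla^2(d^2/2)$. Let $\sigma:[0,1]\to X$ be the perpendicular from $x$ to $C$. The second variation formula gives
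\[
\nabla^2(d^2/2)(a,a)=\int_0^1|J'|^2+k(\sigma',J),
\]
where $J$ is a Jacobi field with $J(0)=a$ and $J(1)$ tangent to $C$. This vanishes only if $a$ is the parallel translate of a tangent vector of $C$, which proves (1).

In (2), part (1) and compactness force $d(p,C_m)\to\infty$. The Hessians are uniformly bounded, so a subsequence converges in $C^1_{loc}$ to a convex function with unit gradient. Such a function is a Busemann function \cite[Lemma 3.4]{BGS}. Moreover $\nabla^2f\geq(d/f)\nabla^2d$, and $\nabla^2d(a,a)=\int_0^d|J'|^2+k(\sigma',J)$, where now $\sigma$ has unit speed and $J(0)$ is the component of $a$ normal to $\sigma$. In the limit each $a\in V$ extends to a parallel Jacobi field along the ray from $p$ to $\xi$.
\end{proof}

\begin{lem}\label{lem:sector}
Let $S$ be a flat sector bounded by the rays from $p$ to $\xi$ and to $\eta$. If $a\in T_pX$ lies in the kernels of both $\nabla^2B_\xi$ and $\nabla^2B_\eta$, then $a$ extends to a parallel null field along $S$.
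\end{lem}

\begin{proof}
Let $c$ be the ray from $p$ to $\eta$, let $T=c'$, and let $a(t)$ be the parallel Jacobi field along $c$ extending $a$. We claim that $h(t)=\nabla^2B_\xi(a(t),a(t))$ vanishes.

Fix $l>0$ and let $c_s:[0,l]\to X$ be the geodesic from $\exp(sa(0))$ to $\exp(sa(l))$. The variation field is $a(t)$, and $Y=\nabla_s\partial_sc_s|_{s=0}$ vanishes at both ends. Differentiate the Jacobi equation in $s$. Using $a'=0$ and $R(a,T)a=0$, we get
\[
Y''+R(Y,T)T=-(\nabla_aR)(a,T)T.
\]
The field $w=\nabla B_\xi$ is parallel along $c$ and $k(w,T)=0$. Hence $\ip{Y,w}''=-\ip{(\nabla_aR)(a,T)T,w}$. By the second Bianchi identity this equals
\[
\ip{(\nabla_TR)(a,T)w,a}+\ip{(\nabla_wR)(a,T)a,T}.
\]
Both terms vanish by \eqref{eq:zero}, the first because $\ip{R(a,T)w,a}=0$ along $c$. So $\ip{Y,w}=0$, and
\[
h(t)=\lim_{s\to0}s^{-2}\big(B_\xi(c_s(t))+B_\xi(c_{-s}(t))-2B_\xi(c(t))\big).
\]
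Since $B_\xi\circ c$ is affine, $h$ is convex. It is also bounded and nonnegative on $[0,\infty)$, and $h(0)=0$. This proves the claim.

Thus each $a(t)$ extends to a parallel Jacobi field along the ray from $c(t)$ to $\xi$, and this defines a field $a$ on $S$. The same argument along these rays, with $\xi$ and $\eta$ exchanged, shows that $a\in\ker\nabla^2B_\eta$ on all of $S$. Therefore $a$ is null. Extend $T$ and $w$ as parallel tangent fields of $S$. Together with $a$ they span a flat subspace, so $\nabla_w\nabla_Ta=R(w,T)a=0$. As $\nabla_Ta=0$ on $c$, the field $a$ is parallel.
\end{proof}

\subsection{Jacobi fields along flats}

A vector field along a flat sector or plane is a \emph{Jacobi field} if its restriction to every segment is one. Its norm is convex, and it is determined by its $1$-jet at any point. Its inner product with a parallel null field is affine. Consequently, if $\mathcal P$ is a space of parallel null fields, the component of a Jacobi field orthogonal to $\mathcal P$ is again a Jacobi field.

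\begin{lem}\label{lem:sard}
For almost every $p\in X$, and every flat sector $S$ with apex $p$, there is a subsector with apex $p$ on which every vector of $T_pX$ is the value of a Jacobi field.
\end{lem}

\begin{proof}
Let $\pi:\mathcal F\to X$ be the bundle of orthonormal $2$-frames. For $\lambda=(x,w_1,w_2)\in\mathcal F$ put $\Phi_\lambda(z)=\exp_x(z_1w_1+z_2w_2)$. Fix an integer $l\geq1$ and let $\Sigma\subset\mathcal F$ be the closed set of frames for which $\Phi_\lambda$ maps the planar sector $0\leq\arg z\leq1/l$ isometrically onto a flat sector.

For $\lambda\in\Sigma$ let $T_\lambda\Sigma$ be the common kernel of the differentials at $\lambda$ of all smooth functions vanishing on $\Sigma$. Choose such functions whose differentials form a basis of the annihilator of $T_\lambda\Sigma$. Near $\lambda$ they cut out a submanifold containing $\Sigma$. At every nearby $\lambda'\in\Sigma$ with $\dim T_{\lambda'}\Sigma=\dim T_\lambda\Sigma$, the tangent space of this submanifold is $T_{\lambda'}\Sigma$. Hence there are countably many submanifolds such that each $\lambda\in\Sigma$ lies on one whose tangent space at $\lambda$ is $T_\lambda\Sigma$. By Sard's theorem, for almost every $p$ we have $d\pi(T_\lambda\Sigma)=T_pX$ for all $\lambda\in\Sigma$ over $p$.

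The acceleration of the image under $\Phi_\lambda$ of a segment in the planar sector is smooth in $\lambda$ and vanishes on $\Sigma$. So its derivative in a direction of $T_\lambda\Sigma$ vanishes, and this is the Jacobi equation for the derivative of $\Phi_\lambda$. Taking all $l$ proves the lemma.
\end{proof}

We shall take limits in the following sense. Suppose given a flat sector or plane, a space $\mathcal P$ of parallel null fields on it, and a space $E$ of Jacobi fields orthogonal to $\mathcal P$. Choose points $z_i$ in it; in the case of a sector, let their distance to the boundary tend to infinity. Translate the $z_i$ into a compact set by $\Gamma$, and pass to a subsequence along which the tangent planes and the spaces of $1$-jets converge. We obtain a flat plane with spaces $\mathcal P$ and $E$ of the same kind and of the same dimensions. A single nonzero Jacobi field, divided by the norm of its $1$-jet at $z_i$, has a nonzero limit.

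\begin{lem}\label{lem:limit}
Let $J\neq0$ be a Jacobi field along a flat plane. Then some limit $J'$ of $J$ satisfies $\nabla_wJ'=0$ and $k(w,J')=0$ for a parallel unit tangent field $w$. In particular, if $J$ is orthogonal to $\mathcal P$, then some geodesic has rank greater than $\dim\mathcal P$.
\end{lem}

\begin{proof}
A Jacobi field of constant norm along a geodesic is parallel, so we may assume that $|J|$ is not constant. Its sublevel sets are then proper closed convex sets which exhaust the plane. Their boundary curves become arbitrarily long and have total turning at most $2\pi$. Choose arcs in them with length tending to infinity and turning tending to zero, and take a limit at their midpoints. The arcs converge to a line on which $|J'|$ is constant. A convex function which is bounded on a line is constant on every parallel line. This gives the first statement. For the second, take one of these lines on which $J'\neq0$.
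\end{proof}

\subsection{Minimizing the trace norm}

From now on $M$ is oriented and $n\geq2$. We use the following consequence of \cite[Theorem 6.1]{Gaifullin}.

\begin{thm}[Gaifullin]\label{thm:gaifullin}
There is a closed oriented smooth $n$-manifold $N_0$ with the following property. If $\norm M=0$, then there are connected finite covers $N\to N_0$ and maps $N\to M$ for which the ratio of the absolute degree to the number of sheets is arbitrarily large.
\end{thm}

Fix a metric on $N_0$ and lift it to all covers. Given a smooth map $u_0:N\to M$ from a finite cover, let $\widehat N\to N$ be the pullback of $X\to M$. Denote the equivariant lift $\widehat N\to X$ again by $u_0$. It is proper.

The \emph{trace norm} $\norm F_*$ of a linear map is the sum of its singular values. Call a smooth $\Gamma$-invariant function $\Psi:\widehat N\times X\to[0,\infty)$ \emph{$L$-admissible} if it is convex in the second variable and
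\[
|\nabla\Psi|\leq L,\qquad \norm{d_y\nabla\Psi(y,x)}_*\leq L.
\]
Gradients and Hessians of such functions always refer to the second variable. For a positive definite endomorphism $G$ of $T_xX$, with orthonormal eigenvectors $e_i$ and eigenvalues $\lambda_i$, put
\[
\mathcal K(G)=\sum_{i,j}\lambda_i\lambda_j\,k(e_i,e_j).
\]

\begin{prop}\label{prop:key}
For each $L$ there is $C=C(N_0,L)\geq1$ with the following property. Let $u_0:N\to M$ have degree $d\neq0$, let $\Psi$ be $L$-admissible, let $\Lambda\geq1$, and let $U\subset X$ be a nonempty open set which embeds in $M$. Then there are $y\in\widehat N$, $x\in U$ and a positive definite endomorphism $G$ of $T_xX$ such that, at $(y,x)$,
\[
\det G\geq\frac{|d|\Vol(U)}{\Vol(N)},\qquad \mathcal K(G)\leq C\Lambda,\qquad \Tr(G\,\nabla^2\Psi)\leq C,\qquad |\nabla\Psi|^2\leq \frac C\Lambda .
\]
\end{prop}

The proof occupies the rest of this section. Constants denoted $C'$ may depend on all the data, and do not enter the final estimate.

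Choose $\delta>0$ so that $\delta\norm{du_0}_*\leq1$ and $\delta\Psi(y,u_0(y))\leq1$ for all $y$. Put
\[
W(y,x)=\Lambda\Psi(y,x)+\tfrac\delta2\,d(x,u_0(y))^2 .
\]
The maps $\log_x=\exp_x^{-1}$ are $1$-Lipschitz, and convexity gives $\ip{\nabla\Psi,-\log_xu_0(y)}\geq-1/\delta$. Hence
\begin{equation}\label{eq:W}
\nabla^2W\geq\Lambda\nabla^2\Psi+\delta,\qquad \norm{d_y\nabla W}_*\leq\Lambda L+1,\qquad |\nabla W|^2\geq\Lambda^2|\nabla\Psi|^2-2\Lambda .
\end{equation}

For a vector valued function $v$ of locally bounded variation, $|Dv|_*$ denotes its variation measure with respect to the trace norm. Such a function is approximately differentiable almost everywhere, and its approximate differential is the density of the absolutely continuous part of $Dv$. See \cite{AFP} for these facts.

\begin{lem}\label{lem:min}
There are an equivariant map $u:\widehat N\to X$ of locally bounded variation, at bounded distance from $u_0$, and a Radon measure $\mu$ on $\widehat N$, with the following properties. Let $F$ be the approximate differential of $u$. For $x\in X$ put $v=\log_xu$. Then
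\begin{equation}\label{eq:mu}
\mu-|Dv|_*\geq\big(\norm F_*-\norm{d\log_x\circ F}_*\big)\,dy\geq0,
\end{equation}
and for every $t>0$ and every compactly supported Lipschitz function $\phi$,
\begin{equation}\label{eq:scalar}
t\int\phi^2\,d\mu-t\int\phi^2\ip{\nabla W(y,u),\log_ux}\leq\int|\nabla\phi|^2+t^2|v|^2\phi^2 .
\end{equation}
\end{lem}

\begin{proof}
For $0<\eps<1$ minimize
\[
\int_N\Tr\sqrt{\eps^2+du^*du}+\eps|du|^{2n}+W(y,u)
\]
over equivariant maps of class $W^{1,2n}_{loc}$. Such maps are continuous. The functional is coercive and its integrand is convex in $du$, so there is a minimizer $u_\eps$. Comparison with $u_0$ bounds the minimum by $C'$. The Euler--Lagrange equation is
\begin{equation}\label{eq:EL}
\int\ip{P+P',\nabla\zeta}+\ip{\nabla W(y,u_\eps),\zeta}=0,
\end{equation}
where $P=du_\eps(\eps^2+du_\eps^*du_\eps)^{-1/2}$ and $P'=2n\eps|du_\eps|^{2n-2}du_\eps$. It holds over $N$ for invariant $W^{1,2n}$ sections $\zeta$ of $u_\eps^*TX$. Summing over $\Gamma$, it also holds over $\widehat N$ for compactly supported ones. We note that:
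\begin{itemize}
\item $P$ has operator norm at most one;
\item $(P+P')du_\eps^*$ is symmetric and nonnegative, with trace at least $\norm{du_\eps}_*-n\eps+2n\eps|du_\eps|^{2n}$;
\item $P'\to0$ in $L^1_{loc}$ as $\eps\to0$, since $\eps\int_N|du_\eps|^{2n}\leq C'$.
\end{itemize}

We first bound $\rho=(1+d(u_\eps,u_0)^2)^{1/2}$ uniformly. For $l\geq1$ take $\zeta=-\rho^{l-1}\log_{u_\eps}u_0$. Then $\nabla\zeta=H\,du_\eps+O(l\rho^{l-1})$, with $H$ symmetric and $H\geq\rho^{l-1}$. Also $\ip{\nabla W,\zeta}\geq-C'\rho^{l-1}$. So \eqref{eq:EL} gives
\[
\int_N\rho^{l-1}\big(|du_\eps|+\eps|du_\eps|^{2n}\big)\leq C'l\int_N\rho^{l-1}\big(1+\eps|du_\eps|^{2n-1}\big).
\]
By Young's inequality, $\int_N|\nabla\rho^l|\leq C'l^{2n+1}\int_N\rho^l$. The Sobolev inequality now yields
\[
\norm\rho_{L^{ln/(n-1)}}\leq(C'l^{2n+1})^{1/l}\norm\rho_{L^l}.
\]
The potential bounds $\norm\rho_{L^1}$, and iteration gives $\rho\leq C'$.

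Therefore, along a sequence $\eps\to0$, the maps $u_\eps$ converge almost everywhere and locally boundedly to an equivariant map $u$ of locally bounded variation, and the measures $\norm{du_\eps}_*\,dy$ converge weakly to a measure $\mu$. Since $\log_x$ is $1$-Lipschitz, lower semicontinuity gives $\mu\geq|Dv|_*$ for every $x$. Let $x$ run through a countable dense set. As $d\log_x$ is nearly isometric near $x$, the absolutely continuous part of $\mu$ has density at least $\norm F_*$. This proves \eqref{eq:mu}.

Finally take $\zeta=-t\phi^2\log_{u_\eps}x$ in \eqref{eq:EL}. The Hessian of $\frac12d(x,\cdot)^2$ is at least the identity, so
\[
t\int\phi^2\norm{du_\eps}_*-t\int\phi^2\ip{\nabla W(y,u_\eps),\log_{u_\eps}x}\leq 2t\int|\phi|\,|\nabla\phi|\,d(x,u_\eps)+o(1).
\]
Letting $\eps\to0$ gives \eqref{eq:scalar}.
\end{proof}

\subsection{A Dirac operator}

Fix $x\in X$. Let $\mathcal S$ be the bundle of complexified Clifford algebras of $T\widehat N\oplus T_xX$, of rank $2^{2n}$, with the connection induced by the Levi-Civita connection of $\widehat N$. Write $c$ for left Clifford multiplication, so that $c(e)^2=-|e|^2$. For $\theta\in T_xX$ put $\bar c(\theta)=\sqrt{-1}\,c(\theta)$. Grade $\mathcal S$ by left multiplication with the normalized volume element. Let $D=\sum c(e_i)\nabla_{e_i}$, and for $\theta:\widehat N\to T_xX$ let
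\[
D_\theta=D+\bar c(\theta).
\]
This operator is odd and symmetric. If $\theta$ is smooth, then
\[
D_\theta^2=\nabla^*\nabla+\mathcal R+|\theta|^2+\sum_ic(e_i)\bar c(\partial_i\theta),
\]
where $|\mathcal R|\leq C_0=C_0(N_0)$. The singular value decomposition shows that the last term has norm at most $\norm{d\theta}_*$. By approximation, if $\theta$ is locally bounded and of locally bounded variation, and $\psi$ is smooth with compact support, then
\begin{equation}\label{eq:weitz}
\norm{D_\theta\psi}^2\geq\int|\nabla\psi|^2+(|\theta|^2-C_0)|\psi|^2-\int|\psi|^2\,d|D\theta|_* .
\end{equation}

Consider the Euclidean model $\theta(z)=Fz$, with $F$ invertible. Choose orthonormal bases with $Fe_i=\lambda_ie_i'$ and $\lambda_i>0$. Then
\[
D_\theta^2=\sum_i\big(-\partial_i^2+\lambda_i^2z_i^2+\lambda_i\,c(e_i)\bar c(e_i')\big),
\]
and the $c(e_i)\bar c(e_i')$ are commuting self-adjoint involutions. The $L^2$ kernel $\mathcal N(F)$ consists of the sections $\exp(-\frac12\sum\lambda_iz_i^2)\,\psi_0$ with $\psi_0$ in their joint $(-1)$-eigenspace. It has dimension $2^n$, and its parity is determined by the sign of $\det F$. For a unit element $\psi\in\mathcal N(F)$, the vector $Fz$ has mean zero and covariance $\frac12(FF^*)^{1/2}$ with respect to $|\psi|^2dz$.

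For $\theta_0=T\log_xu_0$ with $T>0$, the function $\theta_0$ is proper and Lipschitz. So $D_{\theta_0}$ is essentially self-adjoint with compact resolvent, and its domain consists of the $W^{1,2}$ sections with $|\theta_0|\psi\in L^2$. Its graded index is independent of $T$ and is unchanged by bounded perturbations of $\theta_0$. If zero is a regular value, the standard localization as $T\to\infty$ \cite{Witten,Shubin} expresses the index as the sum of the indices of the models at the zeros. Hence the index is $\pm2^nd$.

Now let $u$ be given by Lemma \ref{lem:min}. For $t\geq1$ put
\[
\theta_t=tv+w,\qquad v=\log_xu,\qquad w(y)=-\tfrac12\nabla W(y,x).
\]
Then $\theta_t-(t+\frac\delta2)\log_xu_0$ is bounded, so
\begin{equation}\label{eq:index}
\dim\ker D_{\theta_t}\geq2^n|d| .
\end{equation}
Let $\sigma(s)=\exp_x(sv)$, and define
\begin{align*}
h&=-\ip{\nabla W(y,u),\log_ux}-\ip{\nabla W(y,x),v}=\int_0^1\nabla^2W(\sigma',\sigma')\,ds\ \geq\ \delta|v|^2,\\
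Q_t&=t\big(\norm F_*-\norm{d\log_x\circ F}_*\big)+th+|w|^2 .
\end{align*}
All three terms of $Q_t$ are nonnegative.

\begin{lem}\label{lem:modes}
There is $C_1=C_1(N_0,L)$ such that every unit element $\psi\in\ker D_{\theta_t}$ satisfies
\[
\int Q_t|\psi|^2\leq C_1\Lambda .
\]
Moreover, for every measurable $A\subset\widehat N$,
\[
\int|v|^2|\psi|^2\leq \frac{C'}t,\qquad \norm{\theta_t\psi}^2+\norm{\nabla\psi}^2\leq C't,\qquad \int_A|\psi|^2\leq C'\big(t^{n/2}\Vol A\big)^{2/(n+2)} .
\]
\end{lem}

\begin{proof}
We have $|\theta_t|^2=t^2|v|^2-t\ip{\nabla W(y,x),v}+|w|^2$. Let $\psi$ first be smooth with compact support. Combine \eqref{eq:weitz} with Kato's inequality and with \eqref{eq:scalar} for $\phi=|\psi|$. By \eqref{eq:W} and \eqref{eq:mu} we obtain
\[
\norm{D_{\theta_t}\psi}^2\geq\int\big(Q_t-C_0-\tfrac12(\Lambda L+1)\big)|\psi|^2 .
\]
Such sections form a core, so Fatou's lemma gives the first inequality on the kernel. It bounds $t\int|v|^2|\psi|^2$ and $\int|w|^2|\psi|^2$, and hence $\norm{\theta_t\psi}^2\leq C't$. Next, $\norm{\nabla\psi}^2\leq\norm{D\psi}^2+C_0=\norm{\theta_t\psi}^2+C_0$. Since $\widehat N$ has bounded geometry, the Gagliardo--Nirenberg inequality gives $\norm\psi_{L^{2+4/n}}^2\leq C't^{n/(n+2)}$. H\"older's inequality finishes the proof.
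\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
By \cite[Theorem 3.1.16]{Federer} and approximate differentiability, almost all of $\widehat N$ is a countable disjoint union of measurable sets on each of which $u$ and $F$ agree with a $C^1$ map and its differential. The part where $\det F=0$ has null image. After subdividing, the remainder is a disjoint union of sets $A_j$ on which $u$ agrees with a $C^1$ diffeomorphism between open sets. On these sets put $G=(FF^*)^{1/2}$ and
\[
Q(y)=\tfrac1{12}\mathcal K(G)+\tfrac12\Tr(G\,\nabla^2W)+\tfrac14|\nabla W|^2,
\]
evaluated at $(y,u(y))$.

\smallskip
\emph{Claim. Almost every $x\in X$ has at least $|d|$ preimages $y\in\bigcup A_j$ with $Q(y)\leq C_1\Lambda$.}
\smallskip

Let $y_j$ be the preimage of $x$ in $A_j$, for those $j$ for which there is one, and let $F_j=F(y_j)$. The measure $u_*(dy)$ is locally finite, and its absolutely continuous part has density $\sum_j|\det F_j|^{-1}$. By Lebesgue differentiation, for almost every $x$ this sum is finite, each $y_j$ is a density point of $A_j$, and
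\[
\Vol\{|v|\leq\rho\}=\Big(\sum_j|\det F_j|^{-1}+o(1)\Big)\Vol B(x,\rho)\qquad(\rho\to0).
\]
Fix such an $x$. The part of $\{|v|\leq\rho\}$ in $A_j$ lies within $O(\rho)$ of $y_j$ and accounts for the $j$-th term of the sum. Take $\rho=Rt^{-1/2}$ with $R$ large. The estimates of Lemma \ref{lem:modes} then imply the following. For every $\eps>0$ there are finitely many indices $j$ and a number $R'$ such that, for large $t$, every unit element of $\ker D_{\theta_t}$ has mass at most $\eps$ outside the balls $B(y_j,R't^{-1/2})$.

By \eqref{eq:index} we may choose $2^n|d|$ orthonormal elements of $\ker D_{\theta_t}$ for each $t$. Rescale them at each $y_j$ by
\[
\psi\mapsto t^{-n/4}\psi\big(\exp_{y_j}(z/\sqrt t)\big).
\]
The rescaled sections are bounded in $W^{1,2}_{loc}$. Along a sequence $t\to\infty$ they converge, for all $j$, weakly in $W^{1,2}_{loc}$ and strongly in $L^2_{loc}$. In these coordinates $t^{-1/2}\theta_t\to F_jz$ locally in measure, and $t^{-1/2}\bar c(\theta_t)\psi$ is bounded in $L^2$. So the equation passes to the limit, and the limits lie in $\mathcal N(F_j)$. No mass is lost, by the preceding paragraph. We obtain a linear isometry
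\[
\mathbb C^{2^n|d|}\longrightarrow\bigoplus_j\mathcal N(F_j),\qquad\psi\mapsto(\psi_j).
\]

Up to parallel transport, the differential of $\log_x$ at $\exp_xv$ is $I+\frac16R(\cdot,v)v+O(|v|^3)$. For invertible $F$ and small $H$ we have $\norm{(I+H)F}_*=\norm F_*+\Tr(HG)+O(|H|^2)$. Hence, in the rescaled coordinates at $y_j$, the function $Q_t$ converges locally in measure to
\[
-\tfrac16\Tr\big(G\,R(\cdot,F_jz)F_jz\big)+\nabla^2W(F_jz,F_jz)+\tfrac14|\nabla W|^2 .
\]
Since $F_jz$ has covariance $G/2$, the integral of this function against $|\psi_j|^2$ is $Q(y_j)\norm{\psi_j}^2$. Lemma \ref{lem:modes} and Fatou's lemma give
\[
\sum_jQ(y_j)\norm{\psi_j}^2\leq C_1\Lambda\sum_j\norm{\psi_j}^2 .
\]
Thus the projection of our isometry to the summands with $Q(y_j)\leq C_1\Lambda$ is injective. Each summand has dimension $2^n$, and the claim follows.

Let $A$ be the set of $y\in\bigcup A_j$ with $u(y)\in U$ and $Q(y)\leq C_1\Lambda$. By the claim and the area formula, $\int_A\det G\geq|d|\Vol(U)$. By equivariance $A$ injects into $N$. So some $y\in A$ has $\det G\geq|d|\Vol(U)/\Vol(N)$. With $x=u(y)$, the other three inequalities follow from $Q(y)\leq C_1\Lambda$ and \eqref{eq:W}.
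\end{proof}

\section{Proofs of Theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $M$ is oriented. We first describe the functions to which Proposition \ref{prop:key} will be applied.

Fix a finite smooth partition of unity on $N_0$ subordinate to small balls. Given $u_0:N\to M$, lift it, one sheet at a time, to a partition of unity $\{a_i\}$ on $\widehat N$. Let $z_i\in X$ be the image under $u_0$ of the center of the $i$-th ball. Let $C_{ij}$ be the complete geodesic through $z_i$ and $z_j$, or the point $z_i$ if $z_i=z_j$. Put
\[
\Psi_1(y,x)=\sum_{i,j}a_i(y)a_j(y)f_{C_{ij}}(x).
\]
This function is $L_0$-admissible, with $L_0$ depending only on the partition. The function $\Psi_1(y,\cdot)$ is proper and strictly convex; let $z(y)$ be its minimum point.

For each large $m$ fix a second partition of unity on $N_0$, subordinate to balls of radius $1/m$, with multiplicity bounded independently of $m$. Lift it in the same way to $\{b_l\}$, with centers $y_l'\in\widehat N$, and put
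\[
\Psi(y,x)=\Psi_1(y,x)+\sum_lb_l(y)f_{z(y'_l)}(x).
\]
This is $L_m$-admissible, with $L_m$ independent of $N$ and $u_0$. Let $C_m$ be the constant of Proposition \ref{prop:key} for $L_m$, and take $\Lambda_m=mC_m$ and $U=B(p,1/m)$. By Theorem \ref{thm:gaifullin} we can choose $N$ and $u_0$ so that the proposition gives $y_m$, $x_m$ and $G_m$ with
\[
\det G_m\geq(mC_m\Lambda_m)^n .
\]

\emph{The subspace.} Let $\lambda_1\geq\dots\geq\lambda_n$ be the eigenvalues of $G_m$, with orthonormal eigenvectors $e_i$. Since $(\det G_m)^2=\prod_i\lambda_i\lambda_{n+1-i}$, there is $r\leq(n+1)/2$ with $\lambda_r\lambda_{n+1-r}\geq(mC_m\Lambda_m)^2$. In particular $\lambda_r\geq mC_m\Lambda_m$. Therefore, at $(y_m,x_m)$,
\begin{equation}\label{eq:small}
k(e_i,e_j)\leq\frac1m,\qquad \nabla^2\Psi(e_i,e_i)\leq\frac1m,\qquad|\nabla\Psi|^2\leq\frac1m\qquad(i\leq r,\ j\leq n+1-r).
\end{equation}
Pass to a subsequence along which $r$ is constant and the frames converge. Let $V\subset T_pX$ be the span of the first $r$ limit vectors. The first $n+1-r$ of them lie in $Z(V)$, so $V$ is flat and excessive. As the Ricci curvature is negative at $p$, we have $Z(V)\neq T_pX$. Hence $\dim V\geq2$.

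\emph{The sector.} Only boundedly many weights are nonzero at $y_m$. After relabeling and passing to a subsequence, $a_i(y_m)\to\alpha_i$ and $b_l(y_m)\to\beta_l$. Discard the indices with zero limit. By \eqref{eq:small}, Lemma \ref{lem:dist} applies to each remaining summand of $\Psi(y_m,\cdot)$. So, up to additive constants,
\[
f_{C_{ij}}\to B_{\xi_{ij}},\qquad f_{z(y'_l)}\to B_{\eta_l}
\]
in $C^1_{loc}$, and the Hessians of all these Busemann functions vanish on $V$. Let $v_{ij}$ and $w_l$ be the unit vectors at $p$ pointing to $\xi_{ij}$ and $\eta_l$, and put $g=\sum\alpha_i\alpha_jB_{\xi_{ij}}$. The last inequality in \eqref{eq:small} gives
\begin{equation}\label{eq:balance}
\nabla g(p)=\sum_l\beta_lw_l .
\end{equation}

The function $\Psi_1(y_m,\cdot)-\Psi_1(y'_l,\cdot)$ is $(L_0/m)$-Lipschitz, and $z(y_l')$ minimizes $\Psi_1(y_l',\cdot)$. Hence
\[
\Psi_1(y_m,z(y_l'))-\Psi_1(y_m,x_m)\leq\frac{L_0}m\,d(x_m,z(y'_l)).
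\]
By convexity, $g\leq g(p)$ on the ray from $p$ to $\eta_l$. So $\ip{\nabla g(p),w_l}\leq0$ for all $l$, and \eqref{eq:balance} forces $\nabla g(p)=0$. Thus $p$ minimizes $g$, and $g$ is constant on each of these rays. Fix one of them, with direction $w$ and endpoint $\eta$. Each convex summand $B_{\xi_{ij}}$ of $g$ is affine along it.

We claim that some $v_{ij}$ differs from $\pm w$. Since $f_{C_{ij}}$ is minimal at $z_i$ and at $z_j$, convexity gives $\ip{v_{ij},v_{ii}}\geq0$ and $\ip{v_{ij},v_{jj}}\geq0$. If all the $v_{ij}$ were equal to $\pm w$, they would therefore all coincide. This contradicts $\sum\alpha_i\alpha_jv_{ij}=-\nabla g(p)=0$.

Let $\xi=\xi_{ij}$ with $v_{ij}\neq\pm w$. Since $B_\xi$ is affine along the ray from $p$ to $\eta$, the angle between $\xi$ and $\eta$ is constant along this ray. So it equals their Tits angle, and it lies in $(0,\pi)$. The rays from $p$ to $\xi$ and $\eta$ then bound a flat sector \cite[II.9.8 and II.9.9]{BH}. Lemma \ref{lem:sector} completes the proof.
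\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
Suppose $\norm M=0$. The curvature hypothesis holds on an open set, in which we choose a point $p$ as in Lemma \ref{lem:sard}. Apply Theorem \ref{thm:main} at $p$. Since $\dim Z(V)\leq n+1-r$, we have $\dim V\geq r$. Let $\mathcal P$ be the space of parallel null fields extending $V$.

As $V\neq T_pX$, Lemma \ref{lem:sard} gives a nonzero Jacobi field orthogonal to $\mathcal P$ on a subsector. Taking a limit along the bisector, we obtain the same data on a flat plane. By Lemma \ref{lem:limit} some geodesic has rank at least $r+1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ricci}]
Put $q=\floor{n/2}+1$. The hypothesis says that $\dim Z(v)\leq q$ for all $v\neq0$. In particular every geodesic has rank at most $q$. If $n$ is odd, then $n+2-q=q+1$ and Theorem \ref{thm:rank} applies with $r=q$. The case $n=4$ is \cite[Corollary 1.3]{KW}. So let $n=2q-2\geq8$, and suppose $\norm M=0$.

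By Theorem \ref{thm:main} there is an excessive subspace $V$ at each point $x$. It satisfies $\dim Z(V)=q$ and $\dim V\geq q-1$. The space $A_x=Z(V)$ is spanned by $V$ and at most one more vector, so it is flat. Consequently
\begin{equation}\label{eq:A}
Z(a)=A_x\quad\text{for every nonzero }a\in A_x .
\end{equation}

Apply Theorem \ref{thm:main} at a point as in Lemma \ref{lem:sard}, and take a limit along the bisector. We get a flat plane $\Pi$, a space $\mathcal P$ of parallel null fields of dimension $q-1$, and a space $E$ of Jacobi fields orthogonal to $\mathcal P$ with
\[
\dim E=n-q+1=n/2\geq4 .
\]
After a further limit, Lemma \ref{lem:limit} lets us assume that some nonzero $J\in E$ satisfies $\nabla_wJ=0$ and $k(w,J)=0$ for a parallel unit tangent field $w$.

At each $x\in\Pi$ the values of $\mathcal P$ meet $A_x$ nontrivially, since $(q-1)+q>n$. By \eqref{eq:A} this gives $T_x\Pi\subset A_x$, and then $J(x)\in Z(w)=A_x$. As $A_x$ is flat, $J$ is null. It is therefore affine, in a parallel frame, along every line of $\Pi$. Since $|J|$ is constant in the direction $w$, there are two cases. Either $J$ is parallel, or $|\nabla J|$ is a nonzero constant and $|J|$ tends to infinity in the direction orthogonal to $w$. In the second case we take one more limit in that direction. In both cases we arrive at a flat plane, with $\mathcal P$ and $E$ as before, which also carries a parallel null unit field $a$ orthogonal to $\mathcal P$.

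The Jacobi fields proportional to $a$ are its multiples by affine functions, and they form a space of dimension three. Since $\dim E\geq4$, some element of $E$ has a nonzero component orthogonal to $\mathcal P\oplus\R a$. Lemma \ref{lem:limit} now produces a geodesic of rank at least $q+1$, a contradiction.
\end{proof}

\section{Concluding remarks}

A counterexample to Conjecture \ref{conj}, or to its one-point version from \cite{CW}, must have all of the following properties.
\begin{enumerate}
\item Every point of negative Ricci curvature is the apex of a flat sector along which an excessive subspace extends by parallel null fields.
\item At almost every such point, a subsector admits Jacobi fields with arbitrary value at the apex.
\item If $\Ric_j<0$ at some point, where $2\leq j\leq n$, then some geodesic lying in a flat plane has rank at least $n+3-j$.
\end{enumerate}

The exclusion of $n=6$ in Theorem \ref{thm:ricci} comes from the last step of the proof. In that dimension $\dim E=3$, so $E$ might consist entirely of affine multiples of $a$.

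Two things are missing from Theorem \ref{thm:main} for the purposes of the full conjecture. First, we construct a two-dimensional sector, whereas one would like a flat tangent to all of $V$. The number two enters because points and geodesics are the only totally geodesic subspaces always available for building the potential. Second, we propagate $V$ along the sector, but not $Z(V)$. We ask whether $\norm M=0$ forces every point of $X$ to lie on a complete flat, of some dimension $r\geq1$, whose parallel null fields form a space of dimension greater than $n-r$.

\end{document}
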